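\documentclass[11pt]{amsart}
\usepackage{parskip,geometry,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}

\title[Existence and non-existence of Lefschetz-Bott fibrations]{Existence and non-existence of Lefschetz-Bott fibrations on bundles over symplectic manifolds}
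\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a symplectic Lefschetz-Bott fibration on every complex vector bundle whose dual has a section cutting out a symplectic submanifold. This extends a theorem of Oba on negative line bundles. We then show that the hypersurface assumption in his theorem cannot be dropped for fibrations with compact fibers: there are negative line bundles with no such fibration, over manifolds of dimension $4$ and of every dimension $6,10,14,\dots$. As an application, the degree in Donaldson's theorem on symplectic hypersurfaces has no bound depending only on the dimension. In the appendix, we prove a Lefschetz-type theorem for arbitrary symplectic hypersurfaces in manifolds covered by lines.
\end{abstract}

\maketitle

\section{Introduction}

Lefschetz fibrations are a basic tool for describing Stein fillings of contact manifolds. By a theorem of Giroux and Pardon \cite{GP}, every Stein domain is, up to deformation, the total space of one. Strong fillings that are not Stein call for a wider class of fibrations. A natural candidate is the class of \textit{symplectic Lefschetz-Bott fibrations} of Perutz \cite{Per}, whose critical sets may have positive dimension.

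The first test case is the \textit{negative line bundle} of a closed symplectic manifold $(M,\omega)$ with integral class, that is, a line bundle $L$ such that $c_1(L)$ lifts $-[\omega]$. Its disk bundles are strong fillings of the Boothby-Wang bundle over $M$. Oba \cite[Theorem 1.1]{Oba} constructed a symplectic Lefschetz-Bott fibration on $L$, assuming that $-c_1(L)$ is Poincar\'e dual to a symplectic hypersurface. (His $\omega$ is $2\pi$ times ours.) He treated the holomorphic bundles $\mathcal{O}(-H)$ in \cite[Proposition A.5]{Oba2}. In this article, we extend his theorem to other bundles and decide whether its assumption can be removed.

Our fibrations have compact fibers and are defined on a compact domain in the total space, with its standard symplectic form (Definition \ref{def: on W}). This is the kind of fibration obtained in \cite[Section 3.4]{Oba}, and the kind that produces open books. If nothing is required at infinity, the assumption can be removed for soft reasons (Remark \ref{rem: soft}).

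\begin{theorem}\label{thm: existence}
Let $W$ be a complex vector bundle of positive rank over a closed connected symplectic manifold $(M,\omega)$.
\begin{enumerate}
\item Suppose that a section of $W^*$ cuts out a symplectic submanifold $Z$. Then $W$ admits a horizontally trivial symplectic Lefschetz-Bott fibration with critical set $Z$. The zero-section lies in a fiber, and the regular fibers are homotopy equivalent to $M\setminus Z$.
\item Suppose that $W$ is a line bundle and $W^{\otimes 2}$ is non-trivial. Then $W$ admits a symplectic Lefschetz-Bott fibration with the zero-section in a fiber if and only if $-c_1(W)$ is Poincar\'e dual to a symplectic hypersurface.
\end{enumerate}
\end{theorem}

Here $[\omega]$ need not be integral or related to $W$. Oba's theorem is the case $W=L$ of (1). By a theorem of Auroux \cite{Aur}, part (1) also applies to $W\otimes L^{k}$ for any $W$ and all large $k$. The map we use is the fiberwise linear potential familiar from Kn\"orrer periodicity (see \cite{Hir}).

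Part (2) leaves open that every negative line bundle might admit a fibration of some other shape, or that the hypersurface might always exist. Our main result is that this is not so.

\begin{theorem}\label{thm: none}
Let $n=2$, or let $n\geq 3$ be odd. There is a closed integral symplectic manifold of dimension $2n$ whose negative line bundle admits no symplectic Lefschetz-Bott fibration.
\end{theorem}

Nothing is assumed here about the fibers or the critical set. On the other hand, the theorems of Donaldson \cite{Do} and Giroux \cite{Gi} give, for all large $k$, a symplectic hypersurface dual to $k[\omega]$ with Weinstein complement. Hence $L^k$, the negative line bundle of $(M,k\omega)$, has a fibration whose fibers are \textit{half-dimensional}: they have the homotopy type of a CW complex of dimension at most $n$, as every Weinstein domain of dimension $2n$ does. We show that no uniform power suffices.

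\begin{theorem}\label{thm: powers}
For all $n\geq 2$ and $m\geq 1$, there is an integral symplectic form on a product of $n$ closed surfaces such that none of $L,L^2,\dots,L^m$ admits a symplectic Lefschetz-Bott fibration with half-dimensional fibers. For $n=2$, none of them admits any symplectic Lefschetz-Bott fibration.
\end{theorem}

Recall that the inclusion of a Donaldson hypersurface is $(n-1)$-connected \cite{Do}. The following shows that the degree in Donaldson's theorem cannot be bounded in terms of the dimension.

\begin{corollary}\label{cor}
Let $m\geq 1$. There are closed integral symplectic manifolds $(M^{2n},\omega)$ of each of the following kinds.
\begin{enumerate}
\item For $n=2$: none of $[\omega],\dots,m[\omega]$ is dual to a symplectic surface.
\item For any $n\geq 2$: none of $[\omega],\dots,m[\omega]$ is dual to a symplectic hypersurface with $(n-1)$-connected inclusion.
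\item For any odd $n\geq 3$: the class $[\omega]$ is not dual to any symplectic hypersurface.
\end{enumerate}
\end{corollary}

Hamilton \cite{Ham} gave an obstruction to representing homology classes of $4$-manifolds by symplectic surfaces. To our knowledge, no example was known in which the dual of an integral symplectic class is itself not represented. Our examples exploit the failure, for symplectic classes, of inequalities that hold for K\"ahler classes; see \cite{Wu} for another recent instance of such a failure.

For $n=1$, Oba's assumption always holds. Thus the existence question is settled in every dimension for half-dimensional fibers. For arbitrary fibers it is settled except when $n\geq 4$ is even, a case we have not been able to decide.

This article is organized as follows. Section \ref{sec: bundles} reviews symplectic forms on vector bundles. In Section \ref{sec: LB}, we prove Theorem \ref{thm: existence} and determine the homology class of the critical set of an arbitrary fibration on $L$. Section \ref{sec: surfaces} proves Theorem \ref{thm: powers}, and Section \ref{sec: projective} proves Theorem \ref{thm: none} for odd $n$. The latter proof uses a vanishing theorem for hypersurface complements, which is established in Appendix \ref{sec: lines}.

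\section{Vector bundles}\label{sec: bundles}

Throughout, $(M,\omega)$ is closed, connected and of dimension $2n$. Symplectic submanifolds are closed, but may be disconnected or empty. Hypersurfaces have real codimension $2$. We identify $M$ with the zero-section of a bundle over it, and we usually omit pull-backs of cohomology classes from the notation.

\subsection{Symplectic forms on total spaces}

Let $p:W\to M$ be a Hermitian vector bundle with a unitary connection. Let $\lambda_W$ be the $1$-form on $W$ that vanishes on horizontal vectors and restricts on each fiber to the radial primitive of the standard symplectic form, scaled so that unit disks have area $1$. Set
$$\omega_W=p^*\omega+d\lambda_W.$$
The horizontal and vertical spaces are $\omega_W$-orthogonal, and $\omega_W$ is symplectic near $M$. By the symplectic neighborhood theorem, its germ along $M$ does not depend on the choices, up to a symplectomorphism fixing $M$.

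For a negative line bundle $L$, we use a connection whose connection form $\alpha$ satisfies $d\alpha=p^*\omega$. Then $\omega_L=d((1+|v|^2)\alpha)$ away from $M$, and $\omega_L$ is symplectic on all of $L$. We write $w=-c_1(L)$ and
$$\chi_w=\int_M c(TM)\,\frac{w}{1+w}.$$
If a symplectic hypersurface dual to $w$ exists, then $\chi_w$ is its Euler characteristic.

\subsection{Sections and submanifolds}

Let $Z\subset M$ be a symplectic submanifold. Let $q:N\to Z$ be its symplectic normal bundle, with a compatible complex structure.

\begin{definition}
A section $s$ of $W^*$ \textit{cuts out} $Z$ if $s^{-1}(0)=Z$ and $Ds:N\to W^*|_Z$ is an isomorphism that is homotopic, through isomorphisms, to a complex linear one.
\end{definition}

If $W$ is a line bundle and $-c_1(W)$ is dual to $Z$, such a section exists, because line bundles are classified by $c_1$.

\begin{lemma}\label{lem: normal form}
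Suppose that $s$ cuts out $Z$. We can modify $s$ near $Z$, and choose the metric and connection of $W$, so that the following holds. A neighborhood of $Z$ in $(W,\omega_W)$ is identified with a neighborhood of $Z$ in $(N\oplus N^*,\omega_{N\oplus N^*})$, and there the function $v\mapsto\langle s(p(v)),v\rangle$ is the pairing of $N$ with $N^*$.
\end{lemma}

\begin{proof}
Identify a tubular neighborhood of $Z$ in $M$ with a neighborhood of $Z$ in $(N,\omega_N)$. Over it, identify $W^*$ with $q^*N$ by the complex linear isomorphism in the definition. Using the homotopy, change $s$ near $Z$ into the tautological section of $q^*N$, without creating new zeros. Near $Z$, give $W=q^*N^*$ the metric and connection pulled back from $N^*$. Then $\omega_W=q^*\omega|_Z+d\lambda_N+d\lambda_{N^*}=\omega_{N\oplus N^*}$.
\end{proof}

\section{Lefschetz-Bott fibrations}\label{sec: LB}

\subsection{Preliminaries}\label{sec: prelim}

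We follow \cite{Per,WW} and \cite[Section 3.2]{Oba}.

\begin{definition}\label{def: LB}
Let $(E,\Omega)$ be a compact symplectic manifold with corners. A smooth surjection $\pi:E\to D^2$ is a \textit{symplectic Lefschetz-Bott fibration} if the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The critical set $\Crit(\pi)$ is a closed submanifold of the interior. Near it there is an $\Omega$-compatible almost complex structure $J$ for which $\pi$ is holomorphic and $\Crit(\pi)$ is almost complex.
\item A neighborhood of $\Crit(\pi)$ is foliated by $J$-complex normal slices on which $J$ is integrable, and the complex Hessian of $\pi$ on each slice is non-degenerate.
\item The form $\Omega$ is non-degenerate on $\ker D\pi$.
\item The boundary of $E$ consists of $\pi^{-1}(\del D^2)$ and a horizontal face $\del_hE$, on which $\pi$ is a submersion.
\end{enumerate}
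It is \textit{horizontally trivial} if a neighborhood of $\del_hE$ is the symplectic product of $D^2$ with a collar of the boundary of a fiber, with $\pi$ the projection.
\end{definition}

\begin{definition}\label{def: on W}
A \textit{symplectic Lefschetz-Bott fibration on a bundle} $W$ is such a fibration $\pi:(E,\omega_W)\to D^2$, where $E\subset W$ is a compact domain with corners on which $\omega_W$ is symplectic, and the inclusion $E\to W$ is a homotopy equivalence.
\end{definition}

Our non-existence results do not assume horizontal triviality. The domains we construct are isotopic to disk bundles after rounding corners, so their interiors give fibrations $W\to\C$ as in \cite[Theorem 1.1]{Oba}.

We recall some standard facts (see \cite[Section 2]{Per} and \cite[Section 2.1]{WW}). Let $B$ be a component of $\Crit(\pi)$ of complex codimension $\nu$. By the Morse lemma with parameters, $\pi-\pi(B)$ is near $B$ a non-degenerate complex quadratic form on the normal bundle. This bundle is therefore $R\otimes\C$ for a real bundle $R$ of rank $\nu$.

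By adding small bump functions to $\pi$, we may assume that distinct components have distinct critical values. Fix $z_0\in\del D^2$ and set $F=\pi^{-1}(z_0)$. Choose arcs from $z_0$ to $\del D^2$, disjoint away from $z_0$, one through each critical value. Over the two halves of the arc through $\pi(B)$ lie the \textit{thimble} $T$, with $\del T\subset F$, and the \textit{dual thimble} $T^\vee$. They are disk bundles of $R$ and $iR$, and they meet transversely along $B$. Up to homotopy, $E$ is obtained from $F$ by attaching the thimbles. Hence, with any local coefficients on $E$,
\begin{equation}\label{eq: thimbles}
H_*(E,F)=\bigoplus_T H_*(T,\del T).
\end{equation}

\begin{lemma}\label{lem: branch}
Let $X$ be a connected symplectic hypersurface of $E$ that lies in a fiber of $\pi$ but not in $\Crit(\pi)$. Then $X\cap\Crit(\pi)$ is a symplectic hypersurface of $X$, dual to $-c_1(N_X)$, where $N_X$ is the normal bundle of $X$.
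\end{lemma}

\begin{proof}
Let $x\in X\cap B$, with $B$ as above. If $\nu=1$, the fiber equals $B$ near $B$, so $X=B$, which is excluded. Let $\nu\geq 2$. Near $x$, the set $X\setminus B$ is non-empty, and it is open and closed in the regular part of the cone $z_1^2+\dots+z_\nu^2=0$. The submanifold $X$ cannot contain the whole cone, whose tangent vectors span $T_xE$. For $\nu\geq 3$ the regular part is connected. Hence $\nu=2$, and $X$ is one of the two branches.

Thus $B\subset X$, and in suitable normal coordinates $\pi-\pi(B)=z_1z_2$ and $X=\{z_2=0\}$. The section $(D\pi)^{-1}(1)$ of $N_X$ is defined and non-zero away from $\Crit(\pi)$. Near $B$ it equals $z_1^{-1}\del_{z_2}$, so it has a simple pole there.
\end{proof}

\subsection{Fibrations on vector bundles}

Let $s$ cut out $Z$, and make the choices of Lemma \ref{lem: normal form}. Define
$$\pi_0:W\to\C,\qquad \pi_0(v)=\langle s(p(v)),v\rangle .$$

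\begin{lemma}\label{lem: local}
On a neighborhood of $M$, the map $\pi_0$ has critical set $Z$ and satisfies {\rm(i)--(iii)}. At regular points, $D\pi_0$ preserves the orientation of the symplectic normal plane of the fiber.
\end{lemma}

\begin{proof}
Near $Z$, split $T(N\oplus N^*)$ into horizontal and vertical parts, which are $\omega_W$-orthogonal. Let $J$ be the standard complex structure on the vertical part and any compatible one on the horizontal part. The pairing is invariant under parallel transport, and it is holomorphic on each fiber with non-degenerate Hessian. This gives (i) and (ii). Since $\ker D\pi_0$ is $J$-invariant, the remaining claims also hold near $Z$.

At a point $x\in M\setminus Z$, the derivative $D\pi_0$ vanishes on $T_xM$ and equals $s(x)\neq 0$ on $W_x$. So it is surjective, with symplectic kernel $T_xM\oplus\ker s(x)$ and the right orientation. These conditions are open.
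\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: existence}]
(1) Choose $\epsilon>0$ so that Lemma \ref{lem: local} holds on $\{|v|\leq3\epsilon\}$. As $\epsilon$ may be taken arbitrarily small, our special choice of connection is harmless. The radial vector field of $W$ is tangent to $\pi_0^{-1}(0)$, so this fiber is transverse to the sphere bundles. Hence, for small $\delta>0$,
$$E_0=\{|v|\leq\epsilon,\ |\pi_0(v)|\leq\delta\}$$
satisfies (iv) over the disk of radius $\delta$. The radial field points outwards along both faces, so $E_0$ is isotopic to a disk bundle after rounding corners. The fiber over $\delta$ retracts, along the convex fibers of $p$, onto a copy of $\{|s|\geq\delta/\epsilon\}\simeq M\setminus Z$.

It remains to arrange horizontal triviality. Set $C=\pi_0^{-1}(0)\cap\{\epsilon\leq|v|\leq2\epsilon\}$ and $C_+=C\cap\{|v|=2\epsilon\}$. The normal bundle of $C$ is trivialized by $D\pi_0$. The symplectic neighborhood theorem therefore identifies a neighborhood of $C$ with one of $C\times\{0\}$ in the symplectic product $C\times\C$. We may choose this identification so that the normal derivative $C\to GL^+(2,\R)$ of $\pi_0$ is null-homotopic. Then we can change $\pi_0$ near $C$, away from $\{|v|\leq\epsilon\}$, into a map $\pi$ that still vanishes transversely along $C$ and is the projection to $\C$ near $C_+$.

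For small $\delta$, the part of $\{|\pi|\leq\delta\}$ between $\{|v|=\epsilon\}$ and $C_+\times\C$ is a collar attached to $\del_hE_0$. In this collar the fibers are $C^1$-close to $C$, hence symplectic. The union of $E_0$ and the collar is the desired domain.

(2) Sufficiency follows from (1). Conversely, suppose that $M$ lies in a fiber. If $M\subset\Crit(\pi)$, the Hessian trivializes $W^{\otimes2}$. Otherwise Lemma \ref{lem: branch} gives the hypersurface.
\end{proof}

\begin{remark}\label{rem: soft}
The definition of a fibration over $\C$ in \cite[Section 3.2]{Oba} imposes no condition at infinity. In that sense, every $W$ of positive rank admits a fibration, even one without critical points. Indeed, $TW$ has complex rank greater than $n$, so near $M$ there is a complex linear surjection $TW\to\C$. Holonomic approximation \cite[Theorem 3.1.1]{EM} gives a bounded function, on a tubular neighborhood of an isotopic copy of $M$, whose derivative is $C^0$-close to this surjection. It is a submersion with symplectic fibers.

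To make it surjective, first apply a M\"obius transformation that sends a maximal disk in its image to the upper half-plane, with the pole outside the image. Then apply $z\mapsto(e^z-1)e^{e^z-1}$, which has no critical points and maps the half-plane onto $\C$. The resulting map need not be locally trivial. This is why we require compact fibers.
\end{remark}

\subsection{Critical sets of fibrations on line bundles}

Let $n\geq2$, and let $\pi:E\to D^2$ be any symplectic Lefschetz-Bott fibration on a negative line bundle $L$. Let $B_1,\dots,B_l$ be the components of $\Crit(\pi)$ for which $\nu=2$ and $R$ is orientable. The normal bundle of $B_i$ is then $N_i\oplus N_i^{-1}$ for a line bundle $N_i$, and $\pi-\pi(B_i)=z_1z_2$ near $B_i$. Denote the thimbles of $B_i$ by $T_i$ and $T_i^\vee$.

\begin{proposition}\label{prop: critical}
There are non-zero integers $b_i$ and classes $w_i\in H^2(M;\Z)$ with the following properties.
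\begin{enumerate}
\item $w=\sum_i w_i$, \ $w_iw_j=0$ for $i\neq j$, and $w_i\cap[M]=b_i^2\,p_*[B_i]$.
\item $c(TB_i)=c(TM)(1-w)(1-w^2/b_i^2)^{-1}$ in $H^*(B_i;\Q)$.
\item If $H_{2n-1}(F)=0$, then $l=1$.
\item If $l=1$, then $[\del T_1]=0$ in $H_{2n-1}(F)$, \ $p_*[B_1]=w\cap[M]$, and $\chi(B_1)=\chi_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu\in H_{2n}(E)$ be the generator corresponding to $[M]$, and let $u\in H^2(E,\del E)$ be its Poincar\'e dual. The image of $u$ in $H^2(E)$ is $c_1(L)=-w$.

The fiber $F$ has no closed component. Indeed, such a component is symplectic, so it represents $d\mu$ with $d\neq0$. Its normal bundle then has rationally non-zero Chern class $-dw$, whereas that bundle is trivial. It follows that $H_{2n}(F)=0$. It also follows that $\nu\geq2$ for every critical component, since for $\nu=1$ the manifold $\del T$ would be a union of closed components of $F$. A thimble has dimension $2n+2-\nu$, so \eqref{eq: thimbles} gives an exact sequence
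\begin{equation}\label{eq: exact}
0\to\Z\mu\to\bigoplus_{i=1}^l\Z[T_i]\to H_{2n-1}(F).
\end{equation}
Write $\sum a_i[T_i]$ for the image of $\mu$.

Near $B_i$ we may take $T_i=\{z_2=\bar z_1\}$ and $T_i^\vee=\{z_2=-\bar z_1\}$. Orient both by $B_i$ and $z_1$, so that both are disk bundles of $N_i$. The map $(z,z')\mapsto(z+z',\bar z-\bar z')$ reverses orientation, so $T_i\cdot T_i^\vee=-[B_i]$. Moreover, $T_i^\vee$ is disjoint from $F$, and from $T_j$ and $T_j^\vee$ for $j\neq i$.

The class $u$ restricts on $(T_i,\del T_i)$ to an integer multiple $b_i$ of the Thom class. Restricting further to $B_i$ gives
\begin{equation}\label{eq: euler}
-w|_{B_i}=b_i\,c_1(N_i).
\end{equation}
Since $B_i$ is symplectic of positive dimension, $b_i\neq0$ and $c_1(N_i)$ is not torsion. The same argument applies to $T_i^\vee$, and by \eqref{eq: euler} it yields the same integer $b_i$. We now compute $\mu\cdot T_i^\vee\in H_{2n-2}(E)$ in two ways:
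$$\mu\cdot T_i^\vee=u\cap[T_i^\vee]=b_i[B_i],\qquad \mu\cdot T_i^\vee=\sum_ja_j\,T_j\cdot T_i^\vee=-a_i[B_i].$$
The class $[B_i]$ is not torsion, so $a_i=-b_i$. Consequently
$$w\cap\mu=-u\cap\mu=-\sum_ia_ib_i[B_i]=\sum_ib_i^2[B_i].$$
Let $w_i\in H^2(E)=H^2(M)$ be the Poincar\'e dual of $b_i[T_i^\vee]$. Then $w_i\cap\mu=b_i^2[B_i]$ and $w_iw_j=0$ for $i\neq j$. Poincar\'e duality in $M$ gives $w=\sum w_i$, which proves (1).

Statement (2) follows from $TB_i\oplus N_i\oplus N_i^{-1}\cong TM\oplus L$ and \eqref{eq: euler}. Statement (3) follows from \eqref{eq: exact}. Finally, let $l=1$. The group $H_{2n-1}(F)\cong H^1(F,\del F)$ is torsion-free and $a_1\neq 0$, so $[\del T_1]=0$. Then $a_1=\pm1$ by \eqref{eq: exact}. The rest of (4) follows from (1) and (2).
\end{proof}

\section{Line bundles over products of surfaces}\label{sec: surfaces}

\subsection{Symplectic forms}

Let $\Sigma_1,\dots,\Sigma_n$ be closed oriented surfaces of genus $2$, where $n\geq2$, and let $M_0$ be their product. Write $K_i$ for the canonical class of the $i$-th factor. We use the inflation of Lalonde and McDuff \cite{LM} to give one factor negative area.

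\begin{lemma}\label{lem: form}
There is a symplectic form $\omega_0$ on $M_0$ such that $4n[\omega_0]$ is integral, $c(TM_0)=\prod_i(1-K_i)$, the orientation is the product orientation, and
$$\sum_{j=1}^{n-1}\int_{\Sigma_j}\omega_0=-\frac1n .$$
\end{lemma}

\begin{proof}
Let $\sigma_i$ be a positive area form on $\Sigma_i$ of total area $1$. Let $\Delta\subset\Sigma_1\times\Sigma_n$ be the graph of an orientation-reversing diffeomorphism that pulls $\sigma_n$ back to $-\sigma_1$. Orient $\Delta$ by $\sigma_1$. Then $\Delta\cdot\Delta=2$ and $\Delta\cdot\Sigma_1=-1$. The symplectic form $\rho=\frac12\sigma_1+\frac14\sigma_n$ is positive on $\Delta$.

Identify a neighborhood of $\Delta$ with a disk bundle whose projection is the projection to $\Sigma_1$. Let $s$ be the radius and $\alpha$ a connection form with $d\alpha=-2\sigma_1$. Take $\epsilon$ so small that $\rho$ is positive on the horizontal planes where $s\leq\epsilon$. Choose a non-increasing function $f$ with $f(s)=1-s^2$ near $0$ and $f(s)=0$ for $s\geq\epsilon$. Then
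$$\tau=-d(f\alpha)=-f'\,ds\wedge\alpha+2f\sigma_1$$
is a smooth closed form Poincar\'e dual to $\Delta$. It satisfies
$$\tau^2=-4ff'\,ds\wedge\alpha\wedge\sigma_1\geq0,\qquad \tau\wedge\rho=-f'\,ds\wedge\alpha\wedge\rho+\tfrac12f\,\sigma_1\wedge\sigma_n\geq0 .$$
Hence $\rho+t\tau$ is symplectic for all $t\geq0$. The form
$$\omega_0=\rho+\tau+\frac1{2n}\sum_{1<j<n}\sigma_j$$
is thus deformation equivalent to a product form. The sum in the statement equals $\frac12-1+\frac{n-2}{2n}=-\frac1n$.
\end{proof}

Set $w_0=[\omega_0]$ and consider the polynomial
$$P(t)=\int_{M_0}\left((-1)^{n-1}c(TM_0)\frac{tw_0}{1+tw_0}-tw_0K_1\cdots K_{n-1}\right).$$
We have $P(0)=0$ and $P'(0)=2^{n-1}\sum_{j<n}\int_{\Sigma_j}\omega_0<0$. Given $m$, choose a multiple $d$ of $4n$ so large that $P<0$ on $(0,m/d]$.

Let $q:M\to M_0$ be the product of the coverings associated to $\pi_1(\Sigma_i)\to H_1(\Sigma_i;\Z/d)$. Every integral class of degree one on $M_0$ becomes divisible by $d$ on $M$. Products of such classes generate $H^2(M_0;\Z)$, so every integral class of degree two becomes divisible by $d^2$. Therefore
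$$\omega=q^*\omega_0/d$$
is an integral symplectic form on the product of surfaces $M$. The canonical classes of its factors are the pull-backs of the $K_i$. For $w=k[\omega]$ with $1\leq k\leq m$, we obtain
\begin{equation}\label{eq: violation}
(-1)^{n-1}\chi_w-\int_MwK_1\cdots K_{n-1}=\deg(q)\,P(k/d)<0 .
\end{equation}

\subsection{An inequality for Euler characteristics}

The following use of flat bundles goes back to Lusztig \cite{Lus} and Gromov \cite{Gro}. For $i<n$, let $\V_i$ be the flat bundle on the $i$-th factor of $M$ given by a lift of a Fuchsian representation to $SU(1,1)$. It is the sum of a positive line bundle and a negative one for its Hermitian form, with Chern classes $\pm K_i/2$. Let $\V_n$ be a non-trivial flat unitary line bundle on the last factor, and set $\V=\V_1\boxtimes\dots\boxtimes\V_n$.

Each $\V_i$ has homology only in degree one, so
\begin{equation}\label{eq: vanish}
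H_j(M;\V)=0\quad\text{for }j\neq n.
\end{equation}
The bundle $\V$ has rank $2^{n-1}$ and a flat non-degenerate Hermitian form. Its positive and negative parts satisfy $\mathrm{ch}(\V^+-\V^-)=\pm K_1\cdots K_{n-1}$.

\begin{lemma}\label{lem: signature}
Let $B$ be a closed oriented manifold of dimension $2n-2$ with a map to $M$. Suppose that $H_j(B;\V)=0$ for all $j>n-1$, or for all $j<n-1$. Then
$$(-1)^{n-1}\chi(B)\geq\left|\int_BK_1\cdots K_{n-1}\right| .$$
\end{lemma}

\begin{proof}
Since $\V^*\cong\overline{\V}$, Poincar\'e duality shows that $H^*(B;\V)$ is concentrated in degree $n-1$. Its dimension is therefore $(-1)^{n-1}2^{n-1}\chi(B)$. By the signature theorem for flat Hermitian bundles \cite{Lus}, the intersection form on this space has signature
$$\pm2^{n-1}\int_B\mathrm{ch}(\V^+-\V^-)\,\mathbf{L}(B),$$
where $\mathbf{L}=1+\cdots$ is the multiplicative class of $(x/2)/\tanh(x/2)$. Only the constant term of $\mathbf{L}$ contributes, and the signature is at most the dimension in absolute value.
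\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: powers}]
Let $1\leq k\leq m$ and $w=k[\omega]$. Suppose that the negative line bundle of $(M,k\omega)$ admits a fibration $\pi:E\to D^2$, and apply Proposition \ref{prop: critical}.

First let $n=2$. Each $B_i$ is a surface of positive area in an aspherical manifold, so it is not a sphere. Kneser's inequality \cite{Kn} states that a map $f$ between closed oriented surfaces of positive genus satisfies $|\chi(\text{source})|\geq|\deg f|\,|\chi(\text{target})|$. Applied to the projection of $B_i$ to the first factor, it gives $-\chi(B_i)\geq\int_{B_i}K_1$. By Proposition \ref{prop: critical} (1) and (2),
$$-\chi_w=\int_M(w-c_1(TM))\,w=-\sum_ib_i^2\chi(B_i)\geq\sum_ib_i^2\int_{B_i}K_1=\int_MwK_1 .$$
This contradicts \eqref{eq: violation}.

Now let $n\geq2$ be arbitrary, and suppose that $F$ is half-dimensional. Then $H_{2n-1}(F)=0$, so $l=1$, the class $p_*[B_1]$ is dual to $w$, and $\chi(B_1)=\chi_w$. For $j\geq n+2$, both $H_j(E;\V)$ and $H_{j-1}(F;\V)$ vanish, the former by \eqref{eq: vanish}. Hence $H_j(E,F;\V)=0$. By \eqref{eq: thimbles} and the Thom isomorphism, $H_{j-2}(B_1;\V)=0$. Lemma \ref{lem: signature} now contradicts \eqref{eq: violation}.
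\end{proof}

\begin{remark}
Apart from the topology of $E$, this proof uses only the cohomology class and the Chern classes of the symplectic form. So the conclusion persists when $\omega_L|_E$ is deformed through cohomologous symplectic forms.
\end{remark}

\section{Line bundles over projective bundles}\label{sec: projective}

\subsection{The manifolds}\label{sec: manifolds}

Let $r\geq2$ and $n=2r-1$. On the torus $\T=\C^r/\Z[i]^r$, let $\gamma=\sum dx_j\wedge dy_j$ and $\eta=\mathrm{Re}(dz_1\wedge dz_2)$. Set
$$\beta_1=\gamma+r\eta,\qquad\beta_2=\gamma-r\eta,\qquad\beta_3=\dots=\beta_r=\gamma .$$
These forms are integral, and each of them tames the standard complex structure. Linear families of symplectic forms on $T^4$ were used in a similar way by Karshon \cite{Kar}.

Choose Hermitian line bundles $L_i$ with connections whose Chern forms are $\beta_i$. Let $M$ be the bundle of lines in $\bigoplus_iL_i^{-1}$, and let $\omega$ be the Chern form of the induced connection on $\mathcal{O}(1)$. On the fibers, $\omega$ is the Fubini-Study form. On the horizontal space at a unit vector $z$, which is orthogonal to the fiber, it is $\sum|z_i|^2\beta_i$. Hence $\omega$ is an integral symplectic form. It tames the almost complex structure $J_0$ that is standard on the fibers and is lifted from $\T$ on the horizontal spaces.

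With $w=[\omega]$, we have $c(TM)=\prod_i(1+w-\beta_i)$ and $\prod_i(w-\beta_i)=0$. In particular, $\chi(M)=0$ and $c_1(TM)=rw$ on $\pi_2(M)$. Expand $c(TM)$ in powers of $1+w$. Since $r<n$, only the term $(-1)^r\beta_1\cdots\beta_r$ contributes to $\chi_w$, and we get
\begin{equation}\label{eq: negative}
\chi_w=\int_\T\beta_1\cdots\beta_r=r!-2r^2(r-2)!\leq-6 .
\end{equation}

\subsection{A closed hypersurface in a singular fiber}

Suppose from now on that the negative line bundle $L$ of $(M,\omega)$ admits a symplectic Lefschetz-Bott fibration. We use the notation of Proposition \ref{prop: critical}.

\begin{lemma}\label{lem: one}
We have $l=1$.
\end{lemma}

\begin{proof}
Otherwise, Proposition \ref{prop: critical} (1) gives $w=w'+w''$ with $w'=w_1$ and $w'w''=0$. We have $\int_M(w')^n=\int_Mw'w^{n-1}>0$, and likewise for $w''$. Write $w'=xw+\beta$ with $x\in\Z$ and $\beta\in H^2(\T)$. Since $\beta^n=0$, we have $x\neq0,1$, and so $x(1-x)<0$. Moreover,
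$$0=w'w''=x(1-x)w^2+(1-2x)\beta w-\beta^2 .$$
The classes $1,w,\dots,w^{r-1}$ form a basis of $H^*(M)$ over $H^*(\T)$, so this is impossible for $r\geq3$.

For $r=2$, substitute $w^2=2\gamma w-\beta_1\beta_2$. The coefficient of $w$ shows that $\beta$ is a multiple of $\gamma$, so $\int_\T\beta^2\geq0$. The constant term gives $\int_\T\beta^2=-x(1-x)\int_\T\beta_1\beta_2<0$, a contradiction.
\end{proof}

Write $B=B_1$. By Proposition \ref{prop: critical} (4), $\chi(B)=\chi_w$.

\begin{lemma}\label{lem: X}
There is a connected symplectic hypersurface $X\subset(L,\omega_L)$, homologous to $M$, in which $B$ is a symplectic hypersurface dual to $w$. We have $c_1(N_X)=-w$ and $c(TX)=c(TM)$ in $H^*(X)$.
\end{lemma}

\begin{proof}
The connected manifold $\del T_1$ is null-homologous in $F$, and $F$ has no closed component. So $\del T_1$ bounds a compact connected domain in the interior of $F$. Transport along the arc identifies $F\setminus\del T_1$ with $\pi^{-1}(\pi(B))\setminus B$. The two sides of $\del T_1$ correspond to the two branches of this fiber along $B$. The domain therefore becomes a closed submanifold $X$ of the singular fiber, which contains $B$ and one branch near $B$. It is symplectic away from $B$ by (iii), and along $B$ because its tangent spaces are $J$-invariant.

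Let $[X]=d[M]$, where $d>0$. Then $c_1(N_X)=-dw$, so Lemma \ref{lem: branch} shows that $B$ is dual to $dw$ in $X$. Hence $p_*[B]=d^2\,w\cap[M]$, and $d=1$ by Proposition \ref{prop: critical} (4). The last claim follows from $TX\oplus N_X\cong TM\oplus L$.
\end{proof}

In particular, $\chi(X)=0$ and $c_1(TX)=rw$ on $\pi_2(X)$. We now count \textit{lines}, that is, pseudoholomorphic spheres of area one. The mod $2$ counts $I(X)$ and $I(X;a)$ are defined in Appendix \ref{sec: counts}. Set $a_0=\prod_{i<r}(w-\beta_i)$.

\begin{lemma}\label{lem: counts}
We have $I(X)=I(X;a_0)=1$.
\end{lemma}

\begin{proof}
Consider first $(M,J_0)$. The projection to $\T$ is holomorphic, so the lines are the projective lines in the fibers. Along such a line, $TM$ is an extension of a trivial bundle by $\mathcal{O}(2)\oplus\mathcal{O}(1)^{r-2}$. The linearized operator induces the standard operators on the two pieces, so the line is regular. The lines through a point form $\CP^{r-2}$, and their tangent spaces at that point form the tautological bundle. They sweep out the fiber $\CP^{r-1}$ with degree one. Hence $I(M)=I(M;a_0)=1$.

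Lift $J_0$ to $L$ using the connection. The lift is tamed by $\omega_L$ and makes $|v|^2$ plurisubharmonic. Take also a regular tame structure on $X$, and extend it to a tame structure on $L$ that agrees with the lift outside a compact set.

A line in $L$ has intersection number $-1$ with $M$ and with $X$. By positivity of intersections, all lines lie in $M$ for the first structure and in $X$ for the second. They are regular in $L$, because every real Cauchy-Riemann operator on a line bundle of degree $-1$ over $S^2$ is bijective \cite[Theorem C.1.10]{MS}.

Join the two structures by a generic path that is constant outside a compact set. The maximum principle confines all lines to a compact set, and there is no bubbling because their area is minimal. We obtain a compact cobordism between the two moduli spaces, together with their universal curves and evaluation maps to $L$. The class $a_0$ and the point class are restrictions of classes on $L$; for the point class this uses $[X]=[M]$. So the counts for $X$ and $M$ agree.
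\end{proof}

\begin{lemma}\label{lem: betti}
The rational Betti numbers of $X$ satisfy $b_n(X)=b_{n-1}(X)+1$.
\end{lemma}

\begin{proof}
The manifold $X$ is semipositive. We use the small quantum product $*$ on $H^*(X;\Q)$, with the Novikov variable set to $1$ \cite[Chapter 11]{MS}. It is associative, graded commutative and $\Z/2r$-graded. It equals the cup product in total degree less than $2r$. In total degree $2r$, the only correction is a multiple of the unit given by counting lines. Hence
$$(w-\beta_1)*\dots*(w-\beta_r)=a_0*(w-\beta_r)=\prod_i(w-\beta_i)+\ell\cdot1=\ell\cdot1 .$$
By the divisor axiom, $\ell$ is an integer congruent to $I(X;a_0)$ modulo $2$. In particular, $\ell\neq0$.

Each $\beta_i$ is a sum of products of two classes of degree one, so it is nilpotent for $*$. Therefore $w$ is invertible for $*$. It follows that the dimension of $Q^i=\bigoplus_{j\equiv i\,(2r)}H^j(X;\Q)$ depends only on the parity of $i$. Since $\chi(X)=0$, it does not depend on $i$ at all. Finally, $Q^n=H^n(X;\Q)$ and $Q^{n-1}=H^{n-1}(X;\Q)\oplus H^{2n}(X;\Q)$.
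\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: none}]
The case $n=2$ is contained in Theorem \ref{thm: powers}. For $n=2r-1$, take the manifold of Section \ref{sec: manifolds}, suppose that a fibration exists, and let $B\subset X$ be as above.

By Lemma \ref{lem: counts}, Proposition \ref{prop: vanishing} applies to this pair. Since $2r-2=n-1$, the group $H^j(X,B;\F_2)$ vanishes for $j<n-1$ and has dimension at most one for $j=n-1$. The same is then true over $\Q$. The exact sequence of the pair gives
$$b_j(B)=b_j(X)\ \ (j<n-2),\qquad b_{n-2}(B)\leq b_{n-2}(X)+1,\qquad b_{n-1}(B)\geq b_{n-1}(X)-1 .$$
As $n$ is odd, Poincar\'e duality gives
\begin{align*}
\chi(B)&=2\sum_{j\leq n-2}(-1)^jb_j(B)+b_{n-1}(B),\\
0=\chi(X)&=2\sum_{j\leq n-2}(-1)^jb_j(X)+2b_{n-1}(X)-b_n(X).
\end{align*}
Subtracting and using Lemma \ref{lem: betti}, we find
$$\chi_w=\chi(B)\geq b_n(X)-b_{n-1}(X)-3=-2 .$$
This contradicts \eqref{eq: negative}.
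\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Parts (1) and (3) follow by combining Theorem \ref{thm: existence} with Theorems \ref{thm: powers} and \ref{thm: none}. For (2), take the manifold of Section \ref{sec: surfaces}. Suppose that $H$ is a symplectic hypersurface dual to $w=k[\omega]$, where $k\leq m$, with $(n-1)$-connected inclusion. Then $\chi(H)=\chi_w$, and $H_j(H;\V)=0$ for $j<n-1$ by \eqref{eq: vanish}. Lemma \ref{lem: signature} contradicts \eqref{eq: violation}.
\end{proof}

\appendix

\section{Lines and complements of symplectic hypersurfaces}\label{sec: lines}

In this appendix, we bound the homological dimension of a hypersurface complement without assuming that it is Weinstein. Controlling homology by a family of holomorphic spheres is the idea of Eliashberg, Floer and McDuff \cite{Mc}; see \cite{GSZ} for an application to polarizations. The use of an equivariant square is inspired by quantum Steenrod operations \cite{SW}, but we need only classical ones. All cohomology below has coefficients in $\F_2$.

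\subsection{Counting lines}\label{sec: counts}

Let $(X,\omega)$ be a closed connected integral symplectic manifold of dimension $2n$ with $c_1(TX)=r[\omega]$ on $\pi_2(X)$, where $r\geq2$. A \textit{line} is a $J$-holomorphic sphere of area one, for a tame $J$. Lines are simple and do not bubble. If they are all regular, as they are for generic $J$, the unparametrized lines form a closed manifold $\M$ of dimension $2(n+r-3)$ \cite[Chapters 3 and 5]{MS}.

Let $\M_1\to\M$ be the universal sphere bundle and $\M_2=\M_1\times_\M\M_1$. Denote the evaluation maps by $\ev:\M_1\to X$ and $\ev_1,\ev_2:\M_2\to X$. Let $\psi\in H^2(\M_1)$ be the Euler class of the vertical tangent bundle. For $a\in H^{2r-2}(X)$, set
$$I(X)=\int_{\M_1}\psi^{r-2}\,\ev^*\pt,\qquad I(X;a)=\int_{\M_2}\ev_1^*a\cdot\ev_2^*\pt .$$
By cobordism, these elements of $\F_2$ do not depend on $J$.

\subsection{A vanishing theorem}

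\begin{proposition}\label{prop: vanishing}
Suppose that $I(X)=1$, and let $H\subset X$ be a symplectic hypersurface dual to $[\omega]$. Then $H^j(X,H)=0$ for $j<2r-2$, and $\dim H^{2r-2}(X,H)\leq1$.
\end{proposition}

\begin{proof}
Set $V=X\setminus H$, so that $H^*(X,H)=H^*_c(V)$. Choose $J$ preserving $TH$, generic on $H$ and generic away from $H$. The lines not contained in $H$ are then regular. The lines in $H$ are regular in $H$, and also in $X$, because real Cauchy-Riemann operators on a line bundle of degree $1$ over $S^2$ are surjective \cite[Theorem C.1.10]{MS}.

By positivity of intersections \cite[Proposition 7.1]{CM}, a line not contained in $H$ meets $H$ in exactly one point, and does so transversely. The complement of that point in the domain is a complex affine line.

Let $U=\ev^{-1}(V)\subset\M_1$, and let $\varpi:\mathcal{T}\to U$ be the restriction of the vertical tangent bundle. A point of $\mathcal{T}$ is a triple $(u,z,\xi)$ consisting of a line $u$, a point $z$ of its affine part and a tangent vector $\xi$ at $z$. The map
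$$(u,z,\xi)\mapsto(u,z+\xi,z-\xi)$$
identifies $\mathcal{T}$ with $(\ev_1,\ev_2)^{-1}(V\times V)\subset\M_2$. Since $\M_2$ is compact, the map
$$\Phi:\mathcal{T}\to V\times V,\qquad\Phi(u,z,\xi)=(u(z+\xi),u(z-\xi))$$
is proper. It is $\Z/2$-equivariant for $\xi\mapsto-\xi$ and the exchange of the factors. On the zero-section, it is $\ev$ followed by the diagonal.

Let $a\in H^j_c(V)$, and write $H^*(B\Z/2)=\F_2[h]$. We use compactly supported equivariant cohomology, that is, the reduced Borel cohomology of the one-point compactification. The Steenrod power $\mathcal{P}(a)\in H^{2j}_{c,\Z/2}(V\times V)$ lifts $a\times a$, and its restriction to the diagonal is $\sum_ih^{j-i}Sq^ia$ \cite[Chapter VII]{SE}.

By the Thom isomorphism, $\Phi^*\mathcal{P}(a)$ is the product of the equivariant Thom class of $\mathcal{T}$ with some $y\in H^*_c(U)[h]$. The equivariant Euler class of $\mathcal{T}$ is $h^2+\psi$. Restricting to the zero-section gives
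$$(h^2+\psi)\,y=\sum_{i\geq0}h^{j-i}\,\ev^*Sq^ia .$$
Invert $h$, solve for $y$, and push forward by the proper map $\ev:U\to V$, which lowers degrees by $2(r-2)$. The projection formula yields
\begin{equation}\label{eq: push}
\ev_*y=\sum_{i\geq0}\ \sum_{k\geq r-2}h^{j-i-2k-2}\,Sq^ia\cdot\ev_*(\psi^k).
\end{equation}
We have $\ev_*(\psi^{r-2})=I(X)=1$. So the highest power of $h$ on the right is $h^{j-2r+2}$, and its coefficient is $a$. The left-hand side is a polynomial in $h$. Hence $a=0$ if $j<2r-2$.

Now let $j=2r-2$. Setting $h=0$ in \eqref{eq: push} gives
$$a=(\ev\circ\varpi)_*\Phi^*(a\times a).$$
The push-forward on compactly supported cohomology is Poincar\'e dual to the induced map on homology, so it depends only on the homotopy class of the map. The map $\ev\circ\varpi:\mathcal{T}\to V$ is homotopic to $\ev_1$ through $(u,z,\xi)\mapsto u(z+t\xi)$.

Let $\bar a$ be the image of $a$ in $H^j(X)$. Extending by zero from $\mathcal{T}$ to $\ev_1^{-1}(V)\subset\M_2$, we obtain
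$$a=\ev_{1*}(\ev_1^*a\cdot\ev_2^*\bar a)=D(a)\,a,\qquad\text{where }D(a)=\ev_{1*}\ev_2^*\bar a\in H^0(X)=\F_2 .$$
Thus the linear map $D:H^{2r-2}_c(V)\to\F_2$ is injective.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aur} D.~Auroux, Asymptotically holomorphic families of symplectic submanifolds, \textit{Geom. Funct. Anal.} 7 (1997), 971--995.

\bibitem{CM} K.~Cieliebak and K.~Mohnke, Symplectic hypersurfaces and transversality in Gromov-Witten theory, \textit{J. Symplectic Geom.} 5 (2007), 281--356.

\bibitem{Do} S.~K. Donaldson, Symplectic submanifolds and almost-complex geometry, \textit{J. Differential Geom.} 44 (1996), 666--705.

\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \textit{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem{GSZ} H.~Geiges, K.~Sporbeck and K.~Zehmisch, Subcritical polarisations of symplectic manifolds have degree one, arXiv:2101.02068.

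\bibitem{Gi} E.~Giroux, Remarks on Donaldson's symplectic submanifolds, arXiv:1803.05929.

\bibitem{GP} E.~Giroux and J.~Pardon, Existence of Lefschetz fibrations on Stein and Weinstein domains, \textit{Geom. Topol.} 21 (2017), 963--997.

\bibitem{Gro} M.~Gromov, Positive curvature, macroscopic dimension, spectral gaps and higher signatures, in \textit{Functional analysis on the eve of the 21st century, Vol.~II}, Birkh\"auser, 1996, 1--213.

\bibitem{Ham} M.~J.~D. Hamilton, Representing homology classes by symplectic surfaces, arXiv:1109.5136.

\bibitem{Hir} Y.~Hirano, Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau-Ginzburg models, arXiv:1602.04769.

\bibitem{Kar} Y.~Karshon, Example of a non-log-concave Duistermaat-Heckman measure, \textit{Math. Res. Lett.} 3 (1996), 537--540.

\bibitem{Kn} H.~Kneser, Die kleinste Bedeckungszahl innerhalb einer Klasse von Fl\"achenabbildungen, \textit{Math. Ann.} 103 (1930), 347--358.

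\bibitem{LM} F.~Lalonde and D.~McDuff, The classification of ruled symplectic $4$-manifolds, \textit{Math. Res. Lett.} 3 (1996), 769--778.

\bibitem{Lus} G.~Lusztig, Novikov's higher signature and families of elliptic operators, \textit{J. Differential Geom.} 7 (1972), 229--256.

\bibitem{Mc} D.~McDuff, Symplectic manifolds with contact type boundaries, \textit{Invent. Math.} 103 (1991), 651--671.

\bibitem{MS} D.~McDuff and D.~Salamon, \textit{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{Oba} T.~Oba, Lefschetz-Bott fibrations on line bundles over symplectic manifolds, arXiv:1904.00369.

\bibitem{Oba2} T.~Oba, A four-dimensional mapping class group relation, arXiv:2106.10914.

\bibitem{Per} T.~Perutz, Lagrangian matching invariants for fibred four-manifolds: I, \textit{Geom. Topol.} 11 (2007), 759--828.

\bibitem{SW} P.~Seidel and N.~Wilkins, Covariant constancy of quantum Steenrod operations, \textit{J. Fixed Point Theory Appl.} 24 (2022).

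\bibitem{SE} N.~E. Steenrod and D.~B.~A. Epstein, \textit{Cohomology operations}, Princeton Univ. Press, 1962.

\bibitem{WW} K.~Wehrheim and C.~Woodward, Exact triangle for fibered Dehn twists, arXiv:1503.07614.

\bibitem{Wu} J.~Wu, Aspherical symplectic manifolds with positive first Chern degree, arXiv:2610.34998.

\end{thebibliography}

\end{document}
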